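# Counting and sampling spin systems on random planar maps in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

Spin systems on random planar maps are the standard discrete models of two-dimensional quantum gravity coupled to matter. A few are exactly solvable. For a general interaction, no polynomial-time method was known for estimating the partition function or for drawing a sample. Our first contribution is an algorithm for mirror-symmetric arch models, in which two families of non-crossing arches are attached to a common cycle. It estimates forward weights with Gaussian matrices of polynomial size and then samples backwards. Our second contribution is a reduction of every spin system on random quadrangulations to such a model. This gives a fully polynomial randomized approximation scheme (FPRAS) and a polynomial-time sampler for every symmetric nonnegative interaction matrix, including critical and hard-constraint models. The free energy can also be approximated in polynomial time. The same conclusions hold for Hamiltonian cycles on bicubic planar maps.

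## 1 Introduction

*Planar maps* carrying a spin at each vertex serve as discretized random surfaces, and they enumerate the planar limit of multi-matrix integrals [BIPZ78, GM06]. Without spins, they can be counted by a formula [Tut63] and sampled by a bijection [Sch98]. Exact solutions also exist for special interactions, such as the Ising, hard-particle and Potts models [Kaz86, BDG02, BB11]; see [Kul26] for recent additions. These solutions depend on closing the loop equations, and most multi-matrix models remain unsolved [Lin20].

Two general numerical methods are in use. The first is Markov chain Monte Carlo with edge flips (see, e.g., [WJ05]). Polynomial mixing has been proved for quadrangulations without spins [CS20], but no such bound is known for a general interaction. The second is the positivity bootstrap [Lin20, KZ22, KPPS24], whose semidefinite programs grow exponentially with the truncation level. To our knowledge, it has remained open whether an arbitrary spin system on random planar maps can be approximately counted, or sampled, in polynomial time. On a *prescribed* planar graph, approximate counting is NP-hard for many interactions [GZ26].

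In this paper, we answer both questions positively for quadrangulations. There is no assumption on the temperature, on decay of correlations or on the phase, and the interaction matrix is part of the input.

The proof has two steps. We first treat *arch models*, whose transfer matrix acts on pairs of words and is symmetric. Replacing letters by $N\times N$ Gaussian matrices gives an estimator that can be computed in polynomial time. Its error consists of non-planar diagrams. We show that each handle increases the total weight by at most a polynomial factor, so a polynomial $N$ suffices. We then turn a quadrangulation into an arch diagram by choosing a spanning tree. This weights each map by its number of spanning trees, and we cancel that weight with a two-component Gaussian free field.

Several ingredients are classical.

- Matrix integrals for arch systems appear in [DGG97, GKN99], and random matrix products are used as sketches in [RR20].
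- Our bound on non-planar diagrams combines the scheme decomposition of [CMS09] with an $\ell^2$ argument in the style of Haagerup's inequality [Haa79].
- Strong convergence theorems [HT05, CGH24] control operator norms in related matrix models. Here we need errors on high moments and on all their Fock-space coefficients, and we bound these directly.
- The spanning-tree encoding is Mullin's [Mul67]. The observation that a spanning tree acts as $-2$ free fields goes back to [Dav85, KKM85].
- Backward sampling from approximate forward weights is standard in particle smoothing [GDW04].

Section 2 defines the models. Section 3 describes the algorithm for arch models and states its error bounds. Section 4 contains the main theorem and its corollaries. The proofs are given in Appendices A and B.

**Notation.** We write $[m]=\{1,\dots,m\}$, and $\Sigma^*$ for the set of finite strings over $\Sigma$. The norm $\|\cdot\|$ is the $\ell^2$ norm, and $t(G)$ is the number of spanning trees of a multigraph $G$. The letter $C$ denotes an absolute constant whose value may change between occurrences. An FPRAS for $Z$ returns, with probability at least $3/4$, a value in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$, in time polynomial in $1/\varepsilon$ and the input size. Sizes of maps and diagrams are given in unary.

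## 2 Background

### 2.1 Spin systems on random quadrangulations

Let $\mathcal Q_n$ be the set of planar maps with $n$ faces, all of degree four, and with a distinguished oriented edge. Multiple edges are allowed. Such a map has $2n$ edges and $n+2$ vertices, and it is bipartite. We colour the origin of the root black. For a nonzero, symmetric, nonnegative $q\times q$ matrix $A$, set

$$
Z_n(A)=\sum_{Q\in\mathcal Q_n}\ \sum_{\sigma:V(Q)\to[q]}\ \prod_{uv\in E(Q)}A(\sigma_u,\sigma_v).
$$

The *Gibbs law* gives $(Q,\sigma)$ a probability proportional to its term in this sum. Examples include the ferromagnetic and antiferromagnetic Potts models, proper colourings, and homomorphisms to any finite graph.

### 2.2 Arch models

An *arch model* consists of

- a finite set $S$ of states;
- a finite alphabet $\Sigma=\Sigma_1\sqcup\Sigma_2$, with an involution $a\mapsto\bar a$ that preserves each part;
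- a nonnegative $S\times S$ matrix $B_a$ for each $a\in\Sigma$, not all of them zero.

**A 1 (mirror symmetry).** For every $a\in\Sigma$, $B_{\bar a}=B_a^{\mathsf T}$.

A *word* of length $m$ is a sequence $\omega=(s_0,a_1,s_1,\dots,a_m,s_m)$ of alternating states and letters. Its weight is

$$
w(\omega)=\prod_{i=1}^m B_{a_i}(s_{i-1},s_i).
$$

Position $i$ is *on page* $p$ if $a_i\in\Sigma_p$. A *pair* is a set $\{i,j\}$ of two positions with $a_j=\bar a_i$.

A *diagram* is a word with $s_m=s_0$, together with a partition of $[m]$ into pairs. It is *planar* if no two pairs on the same page cross. Let $W_m$ be the total weight of the planar diagrams of length $m$. Their Gibbs law is proportional to the weight.

### 2.3 The transfer matrix

A *partial diagram* is a word with a set of disjoint pairs such that, on each page, no two pairs cross and no pair encloses an unpaired position. The unpaired positions are called *open*. The *boundary* of a partial diagram is

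$$
x=(s_m,u_1,u_2)\in\mathsf X:=S\times\Sigma_1^*\times\Sigma_2^*,
$$

where $u_p$ lists the open letters of page $p$ from left to right. Let $\psi_k(s,x)$ be the total weight of the partial diagrams of length $k$ with initial state $s$ and boundary $x$.

Define a matrix $T$ on $\mathsf X$ as follows. For $a\in\Sigma_1$, set

$$
T\big((s,u_1,u_2),(s',u_1a,u_2)\big)=T\big((s,u_1\bar a,u_2),(s',u_1,u_2)\big)=B_a(s,s').
$$

Do the same on the last coordinate for $a\in\Sigma_2$, and let all other entries be zero.

Write $s^\circ=(s,\emptyset,\emptyset)$. Reading a partial diagram from left to right, with one stack per page, identifies it with a path of $T$ started at $s^\circ$. Hence

$$
\psi_k(s,x)=T^k(s^\circ,x),\qquad W_m=\sum_s\psi_m(s,s^\circ).
$$

Under A 1 the matrix $T$ is symmetric. Viewing $\psi_k$ as a vector indexed by $S\times\mathsf X$, we get $\langle\psi_j,\psi_k\rangle=W_{j+k}$. By the Cauchy–Schwarz inequality, $k\mapsto W_{2k}$ is log-convex. Moreover $W_0=|S|$.

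Fix an even length $m\ge2$ and put $\rho=W_m^{1/m}$. Alternating a letter with its conjugate shows that $\rho$ is at least the largest entry of any $B_a$, so $\rho>0$. Log-convexity gives

$$
\|\psi_k\|^2=W_{2k}\le |S|\,\rho^{2k},\qquad 0\le k\le m/2. \tag{1}
$$

## 3 Backward sampling with random matrices

### 3.1 The forward estimator

For $a\in\Sigma$ and $0\le i\le m$, let $G_a^{(i)}$ be an $N\times N$ matrix. These matrices are jointly Gaussian and centred, with $G^{(i)}_{\bar a}=(G^{(i)}_a)^*$ and

$$
\mathbb E\big[(G_a^{(i)})_{\alpha\beta}(G_b^{(j)})_{\beta'\alpha'}\big]=N^{-1}\,\mathbf 1\{i=j,\ b=\bar a,\ \alpha=\alpha',\ \beta=\beta'\}.
$$

Thus $G_a^{(i)}$ is a GUE matrix if $a=\bar a$, and a complex Ginibre matrix otherwise.

A *marked word* is a word in which some positions are declared open. Its boundary is defined as for partial diagrams. If page $p$ has $r_p$ open positions, they split the remaining positions of that page into *gaps* $(p,0),\dots,(p,r_p)$. For a gap $\gamma=(p,i)$ with letters $b_1,\dots,b_l$, put

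$$
Y_\gamma(\omega)=\big(G^{(i)}_{b_1}\cdots G^{(i)}_{b_l}\big)_{11}.
$$

This equals $1$ if the gap is empty. For $k\le m$, our estimator is

$$
\widehat\psi_k(s,x)=\sum_\omega w(\omega)\prod_\gamma Y_\gamma(\omega), \tag{2}
$$

where the sum is over marked words of length $k$ with initial state $s$ and boundary $x$. No pairing appears in (2), so it can be evaluated by dynamic programming.

**Algorithm 1 (one forward weight).** *Input:* $k$, $s$ and $x=(s_*,u_1,u_2)$. Return $0$ if $|u_1|+|u_2|>k$.

1. Create a table indexed by $(s',i_1,\alpha_1,i_2,\alpha_2)$, with $s'\in S$, $0\le i_p\le|u_p|$ and $\alpha_p\in[N]$. Initially it equals $1$ at $(s,0,1,0,1)$ and $0$ elsewhere.
2. Repeat $k$ times, each time filling a new table. For every old entry, of value $F$ and state $s'$, every page $p$, every $a\in\Sigma_p$ and every new state $s''$:
   - for each $\beta\in[N]$, add $F\,B_a(s',s'')\,(G_a^{(i_p)})_{\alpha_p\beta}$ to the entry in which $s'$ is replaced by $s''$ and $\alpha_p$ by $\beta$;
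   - if $\alpha_p=1$ and $a$ is letter number $i_p+1$ of $u_p$, add $F\,B_a(s',s'')$ to the entry in which $s'$ is replaced by $s''$ and $i_p$ by $i_p+1$.
3. Return the entry at $(s_*,|u_1|,1,|u_2|,1)$.

The cost is $O(m^3|S|^2|\Sigma|N^3)$ arithmetic operations.

### 3.2 The sampler

We estimate $W_m$ by

$$
\widehat W=\sum_s\operatorname{Re}\widehat\psi_m(s,s^\circ).
$$

To sample, we use the weights $\widehat\psi_k^+=\max(\operatorname{Re}\widehat\psi_k,0)$ and build a path of $T$ from its end. The Gaussian matrices are drawn once.

**Algorithm 2 (backward sampling).**

1. Draw $s$ with probability proportional to $\widehat\psi^+_m(s,s^\circ)$, and set $x_m=s^\circ$.
2. For $k=m-1,\dots,0$, draw $x_k$ with probability proportional to $\widehat\psi_k^+(s,x_k)\,T(x_k,x_{k+1})$.
3. Return the planar diagram encoded by $x_0,\dots,x_m$.

If all the weights vanish at some step, the algorithm returns a fixed planar diagram. Each step has at most $|S|(|\Sigma|+2)$ candidates, so Algorithm 1 is called polynomially many times.

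**Theorem 1.** *There is an absolute constant $C_0\ge1$ with the following property. Assume A 1. Let $m\ge2$ be even, $\Lambda=(|S|m)^{C_0}$, $\eta\in(0,1)$ and $N\ge6m^2\Lambda^{3/2}\eta^{-2}$. Then*

$$
\mathbb E\|\widehat\psi_k-\psi_k\|^2\le\eta^2\rho^{2k},\qquad 0\le k\le m. \tag{3}
$$

*Moreover, $\mathbb E(\widehat W-W_m)^2\le|S|\eta^2W_m^2$, and the law of the output of Algorithm 2 is within $(m+1)\Lambda^{1/2}\eta$ of the Gibbs law in total variation.*

Chebyshev's inequality then gives an FPRAS for $W_m$. The bounds do not depend on the entries of the $B_a$, which affect only the cost of arithmetic.

**Remark 1 (precision).** Suppose the $B_a$ are rational. Each estimate (2) is a polynomial of degree at most $m$ in the Gaussian entries, with coefficients at most exponential in the input size. The vectors $\widehat\psi_k$ have at most exponentially many nonzero coordinates, and $\rho$ is at least the largest entry of the $B_a$. So truncating and rounding the Gaussians to polynomially many bits changes every $\widehat\psi_k$ by at most $\eta\rho^k$ in norm, except with probability at most $\eta$. Both algorithms therefore run in polynomial bit complexity, with the errors changed by constant factors.

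## 4 Application to planar maps

We can now state the main result.

**Theorem 2.** *There are randomized algorithms that, given a nonzero symmetric nonnegative rational matrix $A$, an integer $n\ge1$ and $\varepsilon\in(0,1)$, respectively*

1. *approximate $Z_n(A)$ within a factor $1\pm\varepsilon$, with probability at least $3/4$;*
2. *return a pair $(Q,\sigma)$ whose law is within $\varepsilon$ of the Gibbs law in total variation.*

*Both run in time polynomial in $n$, $1/\varepsilon$ and the bit size of $A$.*

**Remark 2 (external fields).** A fixed positive weight $b(\sigma)$ per vertex can be included. Replace each spin $\sigma$ by $\lceil Mb(\sigma)\rceil$ copies, with $M$ of order $n/\varepsilon$, and divide by $M^{n+2}$. This covers, for instance, the hard-core model at any fugacity.

The estimates behind Theorem 1 also bound the finite-size corrections, which gives access to the free energy.

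**Corollary 1.** *The limit $R(A)=\lim_n Z_n(A)^{1/n}$ exists, and for all $n\ge2$,*

$$
(qn)^{-C}R(A)^n\le Z_n(A)\le(qn)^CR(A)^n .
$$

*For rational $A$, there is an FPRAS for $R(A)$.*

Theorem 1 also applies directly to an unsolved enumeration problem. Let $z_n$ be the number of bicubic planar maps with $2n$ vertices, equipped with a Hamiltonian cycle and a root edge on that cycle. Equivalently, place $2n$ alternating black and white points on a line. Then $z_n$ counts the ways of matching black points to white points by non-crossing arches, each drawn above or below the line [DDGG23]. It is conjectured that $z_n\sim c\,\mu^{2n}n^{\gamma-2}$ with $\gamma=-(1+\sqrt{13})/6$ [GKN99]. No formula is known, and the numerical evidence comes from exact enumeration in exponential time, up to $n=28$ in [DDGG23].

**Corollary 2.** *There is an FPRAS for $z_n$, and these objects can be sampled within total variation distance $\varepsilon$ of uniform in time polynomial in $n$ and $1/\varepsilon$. The growth constant $\mu$ has an FPRAS, and $n^{-C}\mu^{2n}\le z_n\le n^C\mu^{2n}$ for $n\ge2$.*

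## 5 Conclusion

Every finite nearest-neighbour spin system on random planar quadrangulations can be approximately counted and sampled in randomized polynomial time. The polynomials have high degree, and we make no claim of practical efficiency. The reduction in Appendix B uses the fact that a quadrangle can be cut symmetrically along either diagonal. We have not treated triangulations or arbitrary matrix potentials.

## Appendix A. Arch models

### A.1 Pairings and genus

Let $\pi$ be a pairing of $2r$ cyclically ordered points, and write $i^+$ and $i^-$ for the successor and predecessor of $i$. The *corners* are the stretches $(i,i^+)$. The *faces* are the cycles of the permutation

$$
(i,i^+)\mapsto(\pi(i^+),\pi(i^+)^+).
$$

The *degree* of a face is its number of corners. The *genus* $g$ is defined by requiring that there are $r+1-2g$ faces. The empty pairing has one face and genus $0$.

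We use the following standard facts about one-vertex maps [LZ04].

- **(F1)** The genus is a nonnegative integer, and it is zero exactly when $\pi$ is non-crossing. Deleting a pair does not increase it.
- **(F2)** Suppose a pair crosses no other pair. Then corners on opposite sides of it lie in different faces, and $g$ is the sum of the genera of the pairings on its two sides.
- **(F3)** The corner $(i,i^+)$ is a face of degree one exactly when $\pi(i)=i^+$. If it lies in a face of degree two, then $\pi(i^+)=\pi(i)^-$, and the other corner of that face is $(\pi(i)^-,\pi(i))$.

We add one consequence of Euler's formula.

- **(F4)** If there are $f_1$ faces of degree one, then at most $12g+4f_1$ corners lie in faces of degree other than two.

Indeed, the sum of $\deg-2$ over all faces is $4g-2$. Its sum over the faces of degree at least three is therefore $4g-2+f_1$, and $\deg\le3(\deg-2)$ for those faces.

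The genus of a diagram is the sum of the genera of the pairings on its two pages.

### A.2 Proof of Theorem 1

The proof rests on two lemmas. The first bounds the weight of non-planar diagrams.

**Lemma 1.** *Assume A 1. For a suitable absolute constant $C_0$, every even $\ell\le2m$ and every integer $g\ge0$, the diagrams of length $\ell$ and genus at most $g$ have total weight at most $\Lambda^{g+1}\rho^\ell$.*

The second is Wick's formula for matrix entries. We omit the superscript $(i)$, and we consider only pairings that join conjugate letters.

**Lemma 2.** *For strings $b=b_1\cdots b_l$ and $c=c_1\cdots c_{l'}$, write $G_b=G_{b_1}\cdots G_{b_l}$, and likewise for $G_c$. Then*

$$
\mathbb E\,(G_b)_{11}=\sum_\pi N^{-2g(\pi)},\qquad
\mathbb E\,(G_b)_{11}(G_c)_{11}=\sum_\pi N^{-d(\pi)} .
$$

*The sums are over the pairings of $b$ and of $bc$, respectively. The exponent $d(\pi)$ is an integer with $d(\pi)\ge2g(\pi)$. It vanishes exactly when $\pi$ is non-crossing and joins no letter of $b$ to a letter of $c$.*

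Both lemmas are proved in Section A.3.

*Proof of (3).* Fix $k\ge1$, $s$ and $x$; for $k=0$ the estimator is exact. Different gaps use independent matrices. By Lemma 2, $\mathbb E\widehat\psi_k(s,x)$ is a sum of nonnegative terms, and the terms of genus zero add up to $\psi_k(s,x)$. Hence

$$
\mathbb E|\widehat\psi_k(s,x)-\psi_k(s,x)|^2\le\mathbb E|\widehat\psi_k(s,x)|^2-\psi_k(s,x)^2. \tag{4}
$$

Expand the second moment over two marked words $\omega,\omega'$ with initial state $s$ and boundary $x$. The *mirror* of $\omega'$ is obtained by reversing it and conjugating its letters. By A 1 it has the same weight as $\omega'$. The complex conjugate of $Y_\gamma(\omega')$ is the corresponding matrix entry for the mirrored gap.

By Lemma 2, the second moment is therefore a sum of terms $w(\omega)w(\omega')N^{-d}$. Each term carries, for every gap $\gamma$, a pairing $\pi_\gamma$ of that gap of $\omega$ followed by the mirrored gap of $\omega'$. The exponent is $d=\sum_\gamma d(\pi_\gamma)$. The terms with $d=0$ add up to $\psi_k(s,x)^2$. So the right side of (4) is the sum of the terms with $d\ge1$.

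We map each term to a diagram of length $2k$ and weight $w(\omega)w(\omega')$. Concatenate $\omega$ with the mirror of $\omega'$ and keep the pairings $\pi_\gamma$. On each page, pair the $i$-th open position of $\omega$ with the mirror image of the $i$-th open position of $\omega'$. These new pairs cross no pair on their page. By (F2), the diagram has genus $\sum_\gamma g(\pi_\gamma)\le d/2$.

For a given $d$, at most $(3k^2)^d$ terms have the same image, even when $s$ and $x$ vary. To see this, note that a term is determined by its diagram and its open positions. A pairing $\pi_\gamma$ that joins the two halves has $d(\pi_\gamma)\ge1$, so there are at most $d$ such gaps. For each of them, record its page and its first and last positions in $\omega$. The open positions of $\omega$ are then the positions paired with the second half that lie in no recorded interval of their page. Their partners give the open positions of $\omega'$.

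Now sum (4) over $s$ and $x$, and apply Lemma 1:

$$
\mathbb E\|\widehat\psi_k-\psi_k\|^2\le\Lambda\rho^{2k}\sum_{d\ge1}\Big(\frac{3m^2\Lambda^{1/2}}{N}\Big)^d\le\eta^2\rho^{2k}.
$$

The last step holds because the ratio of the series is at most $\eta^2/(2\Lambda)\le1/2$. ∎

*Proof of the remaining claims.* Write $e_k=|\widehat\psi_k-\psi_k|$, coordinatewise. Then $|\widehat W-W_m|\le|S|^{1/2}\|e_m\|$. Since $\rho^m=W_m$, the bound on $\widehat W$ follows from (3).

Run Algorithm 2 with $\psi_k$ in place of $\widehat\psi_k^+$. The transition probabilities telescope, so this exact chain produces the Gibbs law. By the symmetry of $T$, it satisfies

$$
\mathbb P(s,\ x_{k+1}=x)=\psi_{k+1}(s,x)\,\psi_{m-k-1}(s,x)/W_m. \tag{5}
$$

Condition on the matrices, and couple the two chains maximally for as long as they agree. For nonnegative vectors $v\neq0$ and $v'$, the total variation distance between their normalizations is at most $\|v-v'\|_1/\|v\|_1$. This bound equals $1$ when $v'=0$, so it also covers failure of the algorithm. Note too that $|\widehat\psi_k^+-\psi_k|\le e_k$.

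The chains thus disagree on $s$ with probability at most $|S|^{1/2}\|e_m\|/W_m$. If they agree up to $x_{k+1}=x$, they disagree on $x_k$ with probability at most

$$
\sum_{x'}e_k(s,x')\,T(x',x)\big/\psi_{k+1}(s,x).
$$

Averaging this against (5) bounds the probability of a first disagreement at $x_k$ by

$$
\frac1{W_m}\sum_{s,x',x}e_k(s,x')\,T(x',x)\,\psi_{m-k-1}(s,x)
=\frac{\langle e_k,\psi_{m-k}\rangle}{W_m}
\le\frac{\|e_k\|\,\Lambda^{1/2}\rho^{m-k}}{W_m}.
$$

Here we used $\|\psi_j\|^2=W_{2j}\le\Lambda\rho^{2j}$ for $j\le m$, which is Lemma 1 with $g=0$. By (3), each of the $m+1$ contributions has expectation at most $\Lambda^{1/2}\eta$. ∎

### A.3 Proofs of the lemmas

#### A.3.1 Proof of Lemma 1

The case $\ell=0$ is clear. Consider a diagram of length $\ell\ge2$ whose pages have genera $g_1,g_2$, with $g_1+g_2\le g$. We cut it into $O(g+1)$ partial diagrams, joined along $O(g+1)$ bundles of parallel pairs.

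**Step 1: cuts.** A *cut* is one of the $\ell$ spaces between cyclically consecutive positions. Put a cut between $\ell$ and $1$, and one after each multiple of $m/2$. This uses at most four cuts.

On page $p$, let $\pi'$ consist of the pairs that cross at least one other pair of that page. Its genus is at most $g_p$, by (F1). It has no face of degree one, since a pair whose ends are consecutive in $\pi'$ would cross nothing. By (F4), at most $12g_p$ of its corners lie in faces of degree other than two. Put a cut in each such corner.

Every pair $\{i,j\}$ of $\pi'$, with $i<j$, now has a cut between $i$ and $j$. We prove this by induction on $j-i$, taking successors within $\pi'$. If the corner $(i,i^+)$ is not in a face of degree two, it contains a cut. Otherwise $\{i^+,j^-\}$ is a pair of $\pi'$ nested inside $\{i,j\}$, by (F3), and the induction hypothesis applies.

We have made $K\le12g+4$ cuts. They divide $[\ell]$ into $K$ intervals, each of length at most $m/2$. Call a pair *external* if its ends lie in different intervals. Every other pair crosses nothing on its page. So each interval, with its external positions regarded as open, is a partial diagram.

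**Step 2: bundles.** Let $\pi''$ consist of the external pairs of page $p$. Its genus is at most $g_p$. A face of degree one of $\pi''$ contains a cut, so there are at most $K$ such faces.

Call a corner of $\pi''$ a *break* if its face has degree other than two, or if some corner of its face contains a cut. By (F4), there are at most $12g_p+6K$ breaks. They divide the external positions of the page into at most that many *runs*, and each run lies in one interval.

The breaks form a union of faces. Hence, by (F3), $\pi''$ maps each run onto another run and reverses its order. These two runs lie in different intervals. We call them a *bundle*. Over both pages there are at most $6g+6K$ bundles.

**Step 3: schemes.** The *scheme* of the diagram records the cuts and the states at the cuts. For each bundle, it also records the page, the two intervals, the length, and the offsets of the two runs in the open strings of those intervals. This is a list of $O(g+1)$ items, each taking at most $2m|S|+1$ values. There are therefore at most $(|S|m)^{C(g+1)}$ schemes.

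Fix a scheme, and assign to each bundle a variable, namely the string of letters on its first run. These variables determine the open strings of every interval. A diagram is determined by its scheme and its partial diagrams. So the total weight of the diagrams with this scheme is at most

$$
\sum_{\text{strings}}\ \prod_I f_I .
$$

Here $f_I$ is the entry of $\psi_{|I|}$ at the prescribed states and open strings of the interval $I$.

The function $f_I$ depends only on the variables of the bundles that meet $I$. Distinct values of these variables select distinct entries of $\psi_{|I|}$. Hence (1) gives

$$
\|f_I\|\le|S|^{1/2}\rho^{|I|}.
$$

Each variable occurs in exactly two of the functions $f_I$. This implies $\sum\prod_I f_I\le\prod_I\|f_I\|$, a special case of Finner's inequality [Fin92]. To prove it, multiply two of the functions and sum over the variables they share. By the Cauchy–Schwarz inequality, the result has norm at most the product of their norms. Each remaining variable still occurs in exactly two functions, so we can repeat.

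Each scheme thus contributes at most $|S|^{K/2}\rho^\ell$. Summing over schemes proves the lemma. ∎

#### A.3.2 Proof of Lemma 2

Expand the matrix products, placing the letters on a circle with one summation index in each corner. By Wick's formula, a pairing with $r$ pairs contributes $N^{-r}$ and forces the indices to be constant on each face.

In the first expectation, one index is fixed to $1$. This leaves $r-2g$ free faces and gives the weight $N^{-2g}$.

In the second, the indices at the two junctions of $b$ and $c$ are fixed to $1$. If these junctions lie in $f\in\{1,2\}$ faces, the weight is $N^{-d}$ with $d=2g+f-1$. Thus $d=0$ exactly when $g=0$ and $f=1$. In a non-crossing pairing, two corners lie in the same face exactly when no pair separates them. This gives the last claim. ∎

## Appendix B. Spin systems

### B.1 Quadrangulations with a spanning tree

For $Q\in\mathcal Q_n$, the diagonals joining the black corners of each face form a connected planar map $G$ with $n$ edges. Let $\mathfrak t$ be a spanning tree of $G$. In each face of $Q$, draw the black diagonal if it belongs to $\mathfrak t$, and the white diagonal otherwise. This cuts $Q$ into $2n$ triangles.

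The contour of $\mathfrak t$ visits each triangle once. Starting from the root, it crosses the edges of $Q$ in an order $e_0,e_1,\dots,e_{2n}=e_0$, and the $i$-th triangle lies between $e_{i-1}$ and $e_i$. Put $i$ on page 1 if the diagonal bounding that triangle is black, and on page 2 otherwise. Pair the two halves of each face.

We use the following form of Mullin's bijection [Mul67]; see [Ber07, She16].

**Fact.** *This construction is a bijection from the pairs $(Q,\mathfrak t)$ onto the partitions of $[2n]$ into pairs, assigned to two pages, with no crossing on either page. The black vertices of $Q$ are the classes of the equivalence relation on its edges generated by*

- *$e_{i-1}\sim e_i$, for each $i$ on page 2;*
- *$e_{i-1}\sim e_j$ and $e_i\sim e_{j-1}$, for each pair $\{i,j\}$ on page 1.*

*The white vertices are obtained by exchanging the two pages.*

The inverse map glues the triangles and takes polynomial time.

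### B.2 Cancelling the number of spanning trees

Fix $n\ge1$ and $0<\delta\le1/10$. Put

$$
h=1/\lceil n/\delta\rceil,\qquad L=h^{-2},\qquad D=h\mathbb Z^2\cap[-L,L]^2 .
$$

The size of $D$ is polynomial in $n/\delta$.

**Lemma 3.** *Let $H$ be a connected loopless multigraph with $v$ vertices and at most $2n$ edges. Write $\mathcal E(\varphi)=\sum_{uu'\in E(H)}|\varphi_u-\varphi_{u'}|^2$. Then*

$$
h^{2(v-1)}\sum_{\varphi:V(H)\to D}e^{-\pi\mathcal E(\varphi)}=\theta\,\frac{|D|}{t(H)}
\qquad\text{for some }\theta\in[1-5\delta,\,1+\delta].
$$

*Proof.* Let $r=v-1\le2n$. First consider *pinned* fields, which take values in $h\mathbb Z^2$ and vanish at a fixed vertex. Let $\Delta$ be the Laplacian of $H$ with that vertex deleted. The matrix-tree theorem gives $\det\Delta=t(H)$. All eigenvalues of $\Delta$ are at most $\operatorname{tr}\Delta\le4n$.

For $\beta\in\{1,1/2\}$, Poisson summation in each of the two coordinates gives

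$$
h^{2r}\sum_{\varphi\text{ pinned}}e^{-\beta\pi\mathcal E(\varphi)}
=\frac{\beta^{-r}}{t(H)}\Big(\sum_{k\in\mathbb Z^r}e^{-\pi k^{\mathsf T}\Delta^{-1}k/(\beta h^2)}\Big)^2. \tag{6}
$$

The squared sum lies between $1$ and $(1+3e^{-\pi n/(4\delta^2)})^{4n}\le1+\delta$. Each pinned field has at most $|D|$ translates with values in $D$. Taking $\beta=1$ therefore gives $\theta\le1+\delta$.

For the lower bound, apply (6) with $\beta=1/2$. It shows that the pinned fields with $\mathcal E>2n/\delta$ contribute at most

$$
e^{-\pi n/\delta}\,4^n(1+\delta)/t(H)\le\delta/t(H)
$$

to the sum with $\beta=1$.

For every other pinned field, the Cauchy–Schwarz inequality along a path gives $\max_u|\varphi_u|\le2n/\sqrt\delta\le\delta L$. The number of its translates with values in $D$ is then at least

$$
(1-\delta-h/L)^2|D|\ge(1-4\delta)|D|.
$$

Hence $\theta\ge(1-\delta)(1-4\delta)\ge1-5\delta$. ∎

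### B.3 Proof of Theorem 2

We build an arch model with $S=[q]\times D\times[q]$. The state $s_i=(\sigma,x,\tau)$ records the spin $\sigma$ and the field value $x$ at the black end of $e_i$, and the spin $\tau$ at its white end. Each letter also carries a field value $y\in D$, which sits at the midpoint of an edge of $G$.

The letters of page 1 are $a=(\sigma,x,\sigma',x',y)$, with $\bar a=(\sigma',x',\sigma,x,y)$. For every $\tau$, set

$$
B_a\big((\sigma,x,\tau),(\sigma',x',\tau)\big)=h^2\sqrt{A(\sigma,\tau)A(\sigma',\tau)}\;e^{-\pi(|x-y|^2+|x'-y|^2)/2}.
$$

The letters of page 2 are $a=(\tau,\tau',y)$, with $\bar a=(\tau',\tau,y)$. For every $(\sigma,x)$, set

$$
B_a\big((\sigma,x,\tau),(\sigma,x,\tau')\big)=\sqrt2\,h\sqrt{A(\sigma,\tau)A(\sigma,\tau')}\;e^{-\pi|x-y|^2}.
$$

All other entries are zero. Assumption A 1 holds, whatever the signs of the eigenvalues of $A$.

Let $1\le k\le n$, and consider a planar diagram of length $2k$ with positive weight. By the Fact, its pairs encode some $(Q,\mathfrak t)$ with $Q\in\mathcal Q_k$. The form of the $B_a$ and the conjugation of paired letters say precisely that the labels are constant on the equivalence classes in the Fact.

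Such diagrams therefore correspond bijectively to the tuples $(Q,\mathfrak t,\sigma,\varphi)$ in which $\sigma$ is a spin assignment of positive weight and $\varphi:V(H)\to D$ is a field. Here $H$ is obtained from $G$ by subdividing every edge once.

We now compute the weight of such a diagram.

- Each edge of $Q$ receives a factor $\sqrt A$ from each of its two triangles.
- For an edge of $\mathfrak t$, each of the two triangles supplies half the energy of both corresponding edges of $H$.
- For any other edge of $G$, each of the two triangles supplies the full energy of one corresponding edge of $H$.

If $G$ has $V$ vertices, there are $V-1$ pairs on page 1 and $k-V+1$ pairs on page 2. The weight is thus

$$
2^{k-V+1}\,h^{2(V+k-1)}\,e^{-\pi\mathcal E(\varphi)}\prod_{uv\in E(Q)}A(\sigma_u,\sigma_v).
$$

The graph $H$ is loopless, with $V+k$ vertices and $2k$ edges. Also $t(H)=2^{k-V+1}t(G)$, because a spanning tree of $H$ omits one half of each edge outside a spanning tree of $G$.

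Sum the weight over $\varphi$ using Lemma 3, and then over the $t(G)$ choices of $\mathfrak t$. The diagrams that project to $(Q,\sigma)$ have total weight

$$
\theta_Q\,|D|\prod_{uv\in E(Q)}A(\sigma_u,\sigma_v),\qquad\theta_Q\in[1-5\delta,\,1+\delta]. \tag{7}
$$

Take $k=n$. By (7), $W_{2n}/|D|=(1+O(\delta))Z_n(A)$. Moreover, the projection of the Gibbs law on diagrams is within $O(\delta)$ of the Gibbs law on pairs $(Q,\sigma)$.

The sizes of $S$ and $\Sigma$ are polynomial in $q$ and $n/\delta$. Round the entries of the $B_a$ to rationals within a factor $e^{\pm\delta/(2n)}$, preserving A 1. This needs polynomially many bits, since the exponents are at most $8\pi L^2$ in absolute value. It changes the weight of each diagram by a factor within $e^{\pm\delta}$.

Finally, take $\delta$ to be a small constant times $\varepsilon$. Apply Theorem 1 and Remark 1 with $m=2n$ and $\eta$ a small constant times $\varepsilon/((m+1)\Lambda^{1/2})$. ∎

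### B.4 Proofs of the corollaries

*Proof of Corollary 1.* Fix $n\ge2$. Use the unrounded model of Section B.3, built for size $2n$ with $\delta=1/10$. Then $|S|\le(qn)^C$. By (7), $W_{2k}/|D|$ is within a factor $2$ of $Z_k(A)$ for $1\le k\le2n$.

For $n\le k\le2n$, inequality (1) with $m=2k$ and Lemma 1 with $m=2n$ give, respectively,

$$
W_{2n}\le|S|\,W_{2k}^{\,n/k},\qquad W_{2k}\le(2n|S|)^{C_0}\,W_{2n}^{\,k/n}. \tag{8}
$$

Put $\lambda_k=k^{-1}\log Z_k(A)$. It follows from (8) that

$$
|\lambda_k-\lambda_n|\le C\log(qn)/n,\qquad n\le k\le2n.
$$

Summing this bound along $n,2n,4n,\dots$ extends it, with a larger $C$, to all $k\ge n$. So $\lambda_k$ converges to a limit $\log R(A)$, and

$$
|\log Z_n(A)-n\log R(A)|\le C\log(qn).
$$

To approximate $R(A)$, take $n$ of order $\varepsilon^{-1}\log(2q/\varepsilon)$. Estimate $Z_n(A)$ within a factor $2$ by Theorem 2, and return the $n$-th root of the estimate. ∎

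*Proof of Corollary 2.* Take $S=\{0,1\}$, with two conjugate letters $\bullet_p$ and $\circ_p$ on each page $p$. Let $B_{\bullet_p}(0,1)=B_{\circ_p}(1,0)=1$, and let all other entries be zero. Then A 1 holds.

The planar diagrams of positive weight are exactly the arch systems counted by $z_n$, with either colour first, and each has weight one. Hence $W_{2n}=2z_n$. Theorem 1 gives the FPRAS. It also gives the sampler, after exchanging the two colours in the output when necessary. The inequalities (8) hold for this model with $|S|=2$, and the preceding proof yields the claims about $\mu$. ∎

## References

- [BB11] O. Bernardi and M. Bousquet-Mélou. Counting colored planar maps: algebraicity results. *J. Combin. Theory B* 101, 2011.
- [BDG02] J. Bouttier, P. Di Francesco and E. Guitter. Critical and tricritical hard objects on bicolourable random lattices: exact solutions. *J. Phys. A* 35, 2002.
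- [Ber07] O. Bernardi. Bijective counting of tree-rooted maps and shuffles of parenthesis systems. *Electron. J. Combin.* 14, 2007.
- [BIPZ78] E. Brézin, C. Itzykson, G. Parisi and J.-B. Zuber. Planar diagrams. *Comm. Math. Phys.* 59, 1978.
- [CGH24] C.-F. Chen, J. Garza-Vargas and R. van Handel. A new approach to strong convergence II. The classical ensembles. Preprint, 2024.
- [CMS09] G. Chapuy, M. Marcus and G. Schaeffer. A bijection for rooted maps on orientable surfaces. *SIAM J. Discrete Math.* 23, 2009.
- [CS20] A. Caraceni and A. Stauffer. Polynomial mixing time of edge flips on quadrangulations. arXiv:1809.05092.
- [Dav85] F. David. Randomly triangulated surfaces in −2 dimensions. *Phys. Lett. B* 159, 1985.
- [DDGG23] P. Di Francesco, B. Duplantier, O. Golinelli and E. Guitter. Exponents for Hamiltonian paths on random bicubic maps and KPZ. arXiv:2210.08887.
- [DGG97] P. Di Francesco, O. Golinelli and E. Guitter. Meander, folding and arch statistics. arXiv:hep-th/9506030.
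- [Fin92] H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* 20, 1992.
- [GDW04] S. Godsill, A. Doucet and M. West. Monte Carlo smoothing for nonlinear time series. *J. Amer. Statist. Assoc.* 99, 2004.
- [GKN99] E. Guitter, C. Kristjansen and J. L. Nielsen. Hamiltonian cycles on random Eulerian triangulations. *Nucl. Phys. B* 546, 1999.
- [GM06] A. Guionnet and É. Maurel-Segala. Combinatorial aspects of matrix models. arXiv:math/0503064.
- [GZ26] H. Guo and X. Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172.
- [Haa79] U. Haagerup. An example of a non nuclear C\*-algebra which has the metric approximation property. *Invent. Math.* 50, 1979.
- [HT05] U. Haagerup and S. Thorbjørnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. *Ann. of Math.* 162, 2005.
- [Kaz86] V. Kazakov. Ising model on a dynamical planar random lattice: exact solution. *Phys. Lett. A* 119, 1986.
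- [KKM85] V. Kazakov, I. Kostov and A. Migdal. Critical properties of randomly triangulated planar random surfaces. *Phys. Lett. B* 157, 1985.
- [KPPS24] M. Khalkhali, N. Pagliaroli, A. Parfeni and B. Smith. Bootstrapping the critical behavior of multi-matrix models. arXiv:2409.07565.
- [Kul26] A. Kulanthaivelu. Loop equations for multi-matrix models. arXiv:2609.25095.
- [KZ22] V. Kazakov and Z. Zheng. Analytic and numerical bootstrap for one-matrix model and "unsolvable" two-matrix model. arXiv:2108.04830.
- [Lin20] H. W. Lin. Bootstraps to strings: solving random matrix models with positivity. arXiv:2002.08387.
- [LZ04] S. Lando and A. Zvonkin. *Graphs on Surfaces and Their Applications*. Springer, 2004.
- [Mul67] R. C. Mullin. On the enumeration of tree-rooted maps. *Canad. J. Math.* 19, 1967.
- [RR20] B. Rakhshan and G. Rabusseau. Tensorized random projections. arXiv:2003.05101.
- [Sch98] G. Schaeffer. *Conjugaison d'arbres et cartes combinatoires aléatoires*. PhD thesis, Bordeaux, 1998.
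- [She16] S. Sheffield. Quantum gravity and inventory accumulation. *Ann. Probab.* 44, 2016.
- [Tut63] W. T. Tutte. A census of planar maps. *Canad. J. Math.* 15, 1963.
- [WJ05] M. Weigel and W. Janke. The F model on dynamical quadrangulations. arXiv:hep-lat/0409028.
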